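\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\K}{\Bbbk}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\sW}{\mathscr{W}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\reg}{{\operatorname{reg}}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\End}{\operatorname{End}}
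\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Coker}{\operatorname{Coker}}

\newcounter{parno}[section]
\renewcommand{\theparno}{\thesection.\arabic{parno}}
\newcommand{\p}{\par\medskip\refstepcounter{parno}\noindent{\bf\theparno}\ }

\begin{document}
\title{A Gelfand--Kirillov theorem for symplectic reflection algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the symplectic reflection algebras $H_{t,c}$ attached to a finite group $\Gamma$ of automorphisms of a complex symplectic vector space $V$. The ring of fractions of $H_{t,c}$ is shown to be independent of $c$. For $t=1$ it is a matrix algebra over the $\Gamma$-invariants of a Weyl skew field, and for $t=0$ we find that every generalised Calogero--Moser space is Poisson birational to $V/\Gamma$. The same argument shows that all filtered quantisations of a conical symplectic singularity share one skew field of fractions. The result provides a substitute for the Dunkl embedding when $\Gamma$ preserves no Lagrangian subspace.
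\end{abstract}

\section{Introduction}

\p The birational study of noncommutative algebras began with the conjecture of Gelfand and Kirillov that the enveloping algebra of an algebraic Lie algebra has the same skew field of fractions as a Weyl algebra over a polynomial ring \cite{GK66}. Premet showed that this can fail for simple Lie algebras \cite{Pr10}. Nevertheless two weaker statements hold for every complex semisimple Lie algebra $\g$. The conjecture becomes true after a finite extension of the centre \cite{GK69}, and the quotients of $U(\g)$ by the maximal ideals of its centre all have the same skew field \cite{Con74}. Etingof and Ginzburg introduced symplectic reflection algebras in \cite{EG02}, and their spherical subalgebras resemble these quotients in many ways. The Gelfand--Kirillov problem for symplectic reflection algebras goes back to the open questions in \cite[\S 17]{EG02}. One wants to describe their rings of fractions, and in particular to know whether these vary with the deformation parameter. In this paper we prove that they do not, for any finite group.

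\p Let $(V,\omega)$ be a complex symplectic vector space of dimension $2n>0$ and let $\Gamma\subseteq Sp(V)$ be finite. An element $s\in\Gamma$ is a symplectic reflection if $1-s$ has rank two. In that case $\omega_s$ denotes the form which agrees with $\omega$ on the image of $1-s$ and has radical $\ker(1-s)$. Given $t\in\C$ and a conjugation invariant function $c$ on the symplectic reflections, $H_{t,c}$ is the quotient of $T(V)\#\Gamma$ by the relations
$$xy-yx=t\,\omega(x,y)+\sum_s c(s)\,\omega_s(x,y)\,s\qquad(x,y\in V).$$
After rescaling we may assume that $t\in\{0,1\}$. The spherical subalgebra is $eH_{t,c}e$, where $e=|\Gamma|^{-1}\sum_{\gamma\in\Gamma}\gamma$. For $t=0$ it is a commutative Poisson algebra, whose spectrum is the generalised Calogero--Moser space.

We write $Q(B)$ for the classical ring of fractions of a ring $B$. We have $H_{t,0}=W_t\#\Gamma$, where $W_1$ is the Weyl algebra of $V$ and $W_0$ is the symmetric algebra $SV$ with its usual Poisson bracket. We call $\sW_t:=Q(W_t)$ the Weyl field. \emph{Throughout the paper, homomorphisms between commutative algebras with $t=0$ are required to preserve Poisson brackets.}

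\p Suppose that $\Gamma$ is a complex reflection group acting on $V=\h\oplus\h^*$. Then the Dunkl embedding \cite[\S 4]{EG02} shows that $Q(H_{t,c})$ is independent of $c$, and $\sW_t^\Gamma$ is again a Weyl field \cite{EFOS17,Sc20}. For Kleinian groups the isomorphism $\sW_1^\Gamma\cong\sW_1$ is due to Alev and Dumas \cite{AD97}, and for their wreath products the spherical subalgebras can be studied by Hamiltonian reduction \cite{EGGO07}. Results of Gelfand--Kirillov type have also been obtained for Coulomb branches \cite{FHJS25}. These approaches rest on explicit models by differential or difference operators. As far as we know, no such model has been found for a general $\Gamma$, and the dependence on $c$ has remained undecided even for $t=0$.

\p Our main result is the following. It is proved in Section~\ref{proofsec}.

\begin{thm}\label{main}
For every finite $\Gamma\subseteq Sp(V)$, every $c$ and $t\in\{0,1\}$ we have:
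\begin{enumerate}
\item $Q(eH_{t,c}e)\cong\sW_t^\Gamma$;
\item $Q(H_{t,c})\cong\Mat_{|\Gamma|}(\sW_t^\Gamma)\cong\sW_t\#\Gamma$, and the composite may be chosen to be the identity on $\Gamma$.
\end{enumerate}
\end{thm}

In particular every symplectic reflection algebra embeds in $\sW_t\#\Gamma$, just as a rational Cherednik algebra does by means of Dunkl operators. For most symplectic reflection groups we can also identify the fixed field.

\begin{cor}\label{weylcor}
Suppose that $\Gamma$ is generated by symplectic reflections, that it preserves no proper non-zero symplectic subspace, and that $\dim V\geq6$. Then $Q(eH_{t,c}e)\cong\sW_t$ for all $c$, with the possible exception of seven groups, which occur in dimensions $6$, $8$ and $10$.
\end{cor}

\begin{rem}
The field $\sW_1^\Gamma$ is not a Weyl field for every finite group \cite{Ti22}, so the invariants cannot be removed from Theorem~\ref{main}. We do not decide whether it is one for the seven groups above, or for all symplectic reflection groups in dimension four. The theorem reduces these questions to the case $c=0$.
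\end{rem}

\p One step of the proof is taken from Topley's Morita theorem for modular finite $W$-algebras \cite{To17}. There a whole family of central reductions is treated at once. One chooses a \emph{global basis} which works on every fibre, uses it to write down a single homomorphism over the base, and then proves bijectivity on fibres and by comparing associated graded modules. We use his map from the regular module to a sum of copies of a generator to obtain the matrix algebra in part (2). Similar bases over the space of deformation parameters appear in the proof of part (1), which is the new assertion.

The family of spherical subalgebras is not trivial, so it must first be enlarged. By work of Namikawa and Losev it consists of the global sections of a family of sheaves on a terminalisation of $V/\Gamma$. We restrict these sheaves to an open set with two properties. The deformation classes vanish on it, which makes the family formally trivial. Its functions have non-negative degree, which makes the formal trivialisation algebraic. This set is part of the open attracting cell in the sense of Bia{\l}ynicki-Birula \cite{BB73}. Its prototype is the cotangent bundle of the big cell of a flag variety, which underlies Conze's theorem \cite{Con74}.

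\p In Section~\ref{srasec} we collect standard facts about $H_{t,c}$. Section~\ref{defsec} recalls the deformation theory of conical symplectic singularities and constructs the open set. In Section~\ref{famsec} we prove a rigidity statement for graded families, and show how to extend line bundles over the parameter space. The main theorem is proved in Section~\ref{proofsec} and Corollary~\ref{weylcor} in Section~\ref{weylsec}. The last section records the corresponding theorem for an arbitrary conical symplectic singularity (Theorem~\ref{general}).

\section{Symplectic reflection algebras}\label{srasec}

\p Filtrations on algebras are increasing, exhaustive and indexed by the non-negative integers. Let $A$ be a graded Poisson algebra whose bracket has degree $-d<0$. A \emph{filtered quantisation} of $A$ is a filtered algebra with $[F_i,F_j]\subseteq F_{i+j-d}$ whose associated graded Poisson algebra is $A$. A \emph{filtered Poisson deformation} is a commutative filtered Poisson algebra with $\{F_i,F_j\}\subseteq F_{i+j-d}$ whose associated graded Poisson algebra is $A$.

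\p\label{pbw} Filter $H_{t,c}$ by placing $V$ in degree one and $\Gamma$ in degree zero. By \cite[Theorem~1.3]{EG02} we have $\gr H_{t,c}=SV\#\Gamma$. Hence $H_{t,c}$ is prime and Noetherian, and
$$\gr(H_{t,c}e)=SV,\qquad\gr(eH_{t,c}e)=(SV)^\Gamma.$$
By \cite[Theorem~1.6]{EG02} the algebra $eH_{0,c}e$ is commutative. (These results are stated there for indecomposable $V$. The general case follows by passing to the normal subgroup generated by the symplectic reflections, whose algebra is a tensor product of indecomposable ones and a factor $W_t$.)

If $t$ and the $c(s)$ are treated as variables of degree two, it follows that $t^{-1}(ab-ba)$ is a bracket of degree $-2$ on the spherical subalgebra. This defines the Poisson structure at $t=0$. Setting $c=0$ shows that it reduces to the usual bracket on $(SV)^\Gamma$. Thus $eH_{1,c}e$ is a filtered quantisation of $(SV)^\Gamma$, and $eH_{0,c}e$ is a filtered Poisson deformation of it.

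\p\label{growth} We use Goldie's theorem freely; see \cite[Ch.~2]{MR01}. We also use the standard equality $Q(B)^G=Q(B^G)$ for a finite group $G$ acting on a Noetherian $\C$-algebra $B$ which is a domain. In particular $Q(eH_{t,0}e)=\sW_t^\Gamma$. Likewise $Q(H_{t,0})=\sW_t\#\Gamma$.

Sizes of modules will be compared in the following way. Let $A$ be a finitely generated, non-negatively graded commutative domain of Krull dimension $\ell\geq1$ over the field $A_0$. Let $M$ be a finitely generated graded $A$-module. If $M$ is torsion then $\dim M_{\leq i}=O(i^{\ell-1})$. Otherwise $\dim M_{\leq i}$ is at least a positive multiple of $i^\ell$ for large $i$.

\p\label{gammabasis} Put $E=Q(SV)$ and $D=|\Gamma|$. By the normal basis theorem, for each irreducible $\Gamma$-module $\tau$ the graded $(SV)^\Gamma$-module $\Hom_\Gamma(\tau,SV)$ has rank $\dim\tau$. Choosing $\dim\tau$ independent homogeneous elements in each of these, we obtain a basis of $E$ over $E^\Gamma$ which consists of homogeneous elements of $SV$ and spans a $\Gamma$-stable subspace over $\C$.

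Apply the symmetrisation map $SV\to H_{t,c}$ to this basis and multiply on the right by $e$. This gives $b_1,\dots,b_D\in H_{t,c}e$ whose symbols are the chosen basis, and
\begin{equation}\label{gammaaction}
\gamma b_j=\sum_i\gamma_{ij}b_i\qquad(\gamma\in\Gamma)
\end{equation}
for scalars $\gamma_{ij}$ which do not depend on $t$ or $c$.

\section{Deforming a symplectic singularity}\label{defsec}

\p\label{conical} In this section and the next, $Y=\Spec A$ is any \emph{conical symplectic singularity} of positive dimension. This means that $Y$ is a normal affine variety whose smooth locus carries a symplectic form which extends to a regular form on a resolution, that $A=\bigoplus_{i\geq0}A_i$ with $A_0=\C$, and that the Poisson bracket has degree $-d<0$. By \cite{Be00} such a variety has rational singularities, and $A=(SV)^\Gamma$ is an example with $d=2$.

\p We fix a $\Q$-factorial terminalisation $X\to Y$, which exists by \cite{BCHM10}. We need the following properties. For (1) and (2) see \cite{Na08} and \cite[\S 2]{Lo22}; for (3) see \cite{Na15} and \cite[\S 4.4]{LMM21}.

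\begin{prop}\label{terminal}
\begin{enumerate}
\item The morphism $X\to Y$ is projective and birational. The action of $\C^\times$ lifts to $X$, and the form extends to a symplectic form of weight $d$ on $X^\reg$.
\item The variety $X$ has rational singularities, and its singular locus has codimension at least four.
\item The space $\fP:=H^2(X^\reg,\C)$ is spanned by first Chern classes of line bundles on $X$.
\end{enumerate}
\end{prop}

In (3) it makes no difference whether the line bundles are taken on $X$ or on $X^\reg$, since $X$ is $\Q$-factorial. As $X$ and $Y$ both have rational singularities, $H^0(X,\cO)=A$ and $H^i(X,\cO)=0$ for $i>0$. Moreover $X$ is Cohen--Macaulay, so (2) gives
\begin{equation}\label{depth}
H^i(\Omega^\reg,L)=H^i(\Omega,L)\qquad(i\leq2)
\end{equation}
for every line bundle $L$ on $X$ and every open $\Omega\subseteq X$.

\p\label{chart} We now construct the open set mentioned in the introduction. Choose ample line bundles $L_1,\dots,L_r$ on $X$, with $r\geq1$, whose Chern classes span $\fP$. Replacing them by high powers, we may assume that each $L_j$ is $\C^\times$-equivariant and very ample over $Y$, and that $H^1(X,L_j)=0$.

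The graded $A$-module $H^0(X,L_j)$ is finitely generated, so its degrees are bounded below. Twist the equivariant structure so that the lowest degree is zero, and pick a non-zero section $s_j$ of degree zero. Put
$$U:=\{x\in X: s_j(x)\neq0\text{ for all }j\},\qquad R:=\C[U],$$
and let $N_j:=s_j^{-1}H^0(X,L_j)$. Thus $A\subseteq N_j\subseteq R$.

\begin{lem}\label{chartlem}
\begin{enumerate}
\item $U$ is a non-empty $\C^\times$-stable affine open subset of $X$.
\item $R$ is generated as an algebra by $N_1,\dots,N_r$, and is non-negatively graded.
\item Each $N_j/A$ is a finitely generated torsion $A$-module.
\item The restriction map $\fP\to H^2(U^\reg,\C)$ is zero.
\end{enumerate}
\end{lem}

\begin{proof}
A finite set of homogeneous generators of $H^0(X,L_j)$ containing $s_j$ defines a closed embedding $X\to Y\times\PP^m$ for some $m$. It identifies $U_j:=\{s_j\neq0\}$ with a closed subvariety of $Y\times\mathbb{A}^m$. Hence $U_j$ is affine and $\C[U_j]$ is generated by $N_j$. Since $X$ is separated and irreducible, $U=\bigcap U_j$ is affine and non-empty, and $R$ is generated by the $\C[U_j]$. The $N_j$ are non-negatively graded by the choice of $s_j$. This proves (1) and (2). Part (3) holds because $X\to Y$ is projective and birational. Part (4) holds because every $L_j$ is trivial on $U$.
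\end{proof}

\p Let $P:=\C[\fP][\hbar]$, graded with $\fP^*$ and $\hbar$ in degree $d$, and let $\m$ be the ideal generated by $\fP^*$ and $\hbar$. Let $L$ be an equivariant line bundle on $X$. A \emph{formal family with fibre $L$} is a sequence $\F=(\F_k)_{k\geq1}$, where $\F_k$ is a $\C^\times$-equivariant sheaf of flat $P/\m^k$-modules on $X^\reg$, together with identifications
$$\F_k=\F_{k+1}/\m^k\F_{k+1},\qquad\F_1=L|_{X^\reg}.$$
Equivariance includes the requirement that the sections over each stable open set are graded by the action. For a stable open set $\Omega\subseteq X$ we define the graded $P$-module
$$\F[\Omega]:=\bigoplus_i\ \varprojlim_k H^0(\Omega^\reg,\F_k)_i.$$

\begin{lem}\label{globalbasis}
Suppose that $H^1(\Omega,L)=0$ and that $M:=H^0(\Omega,L)$ is non-negatively graded. Then every homogeneous element of $M$ lifts to a homogeneous element of $\F[\Omega]$. Any such lift of a homogeneous basis of $M$ is a basis of $\F[\Omega]$ over $P$.
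\end{lem}

\begin{proof}
Flatness and (\ref{depth}) give exact sequences of graded spaces
$$0\to M\otimes\m^k/\m^{k+1}\to H^0(\Omega^\reg,\F_{k+1})\to H^0(\Omega^\reg,\F_k)\to0.$$
So lifts exist, and by induction a lifted basis identifies $H^0(\Omega^\reg,\F_k)$ with $M\otimes P/\m^k$. Since $M$ is non-negatively graded, the latter agrees with $M\otimes P$ in degrees less than $kd$. Now pass to the limit in each degree.
\end{proof}

Borrowing the term from \cite{To17}, we call such a lift a \emph{global basis}. The lemma applies whenever $\Omega\in\{X,U\}$ and $L\in\{\cO,L_1,\dots,L_r\}$.

\p\label{reductions} An \emph{$\hbar$-algebra} is an associative $P$-algebra with a $P$-bilinear Lie bracket which is a derivation in each argument and satisfies $ab-ba=\hbar\{a,b\}$. In the graded case the bracket is required to have degree $-d$. A \emph{graded family with fibre $R$} is a graded $\hbar$-algebra $\B$ which has a homogeneous basis over $P$, together with an identification $\B/\m\B=R$ of graded Poisson algebras. The same definition applies with $A$ in place of $R$.

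Let $\K\supseteq\C$ be a field, $t\in\{0,1\}$ and $\lambda\in\fP\otimes\K$. Evaluation at $\lambda$ and $\hbar\mapsto t$ define a homomorphism $P\to\K$, and we form the \emph{central reduction}
$$\B_{t,\lambda}:=\B\otimes_P\K.$$
It is filtered by the spans of the basis elements of degree at most $i$, and $\gr\B_{t,\lambda}=R\otimes\K$. In particular it is a Noetherian domain. For $t=0$ it is a commutative Poisson algebra. We use the same notation and filtration for graded free $P$-modules. Only the case $\K=\C$ is needed for Theorem~\ref{main}.

\p The next theorem is the main external ingredient in our proof.

\begin{thm}[Namikawa, Losev]\label{NL}
There is a formal family $\D$ of sheaves of $\hbar$-algebras, with fibre the Poisson sheaf $\cO$, such that $\A:=\D[X]$ has the following properties.
\begin{enumerate}
\item Every filtered Poisson deformation of $A$ is isomorphic to $\A_{0,\lambda}$ for some $\lambda\in\fP$.
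\item Every filtered quantisation of $A$ is isomorphic to $\A_{1,\lambda}$ for some $\lambda\in\fP$.
\end{enumerate}
\end{thm}

Here $\D_k$ is the reduction modulo $\m^k$ of the canonical quantisation \cite{BK04} of the smooth locus of the universal Poisson deformation of $X$ over $\fP$. For (1) see \cite{Na11} and \cite[\S 2]{Lo22}. For the construction and for (2) see \cite[\S 3]{Lo22}, in particular Theorem~3.4 there. The algebra used in that paper consists of the $\C^\times$-finite global sections of the canonical quantisation. It is graded free over $P$ with fibre $A$, so Lemma~\ref{globalbasis} identifies it with $\D[X]$.

\section{Graded families and their central reductions}\label{famsec}

\p\label{firstorder} Let $\C[\epsilon]$ denote the dual numbers. A Poisson deformation of a smooth symplectic variety $Z$ over $\C[\epsilon]$ carries a relative symplectic form $\omega_\epsilon$. Its cohomology class is $[\omega]+\epsilon\kappa$ for some $\kappa\in H^2(Z,\C)$, and the formation of $\kappa$ commutes with restriction to open subsets. Such deformations are classified by the hypercohomology $\mathbb{H}^2(Z,\Omega_Z^{\geq1})$ of the truncated de Rham complex, and $\kappa$ is the image of the classifying element in de Rham cohomology; see \cite{KV02,Na08}. The kernel of this map is a quotient of $H^1(Z,\cO)$.

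By (\ref{depth}) we have $H^1(U^\reg,\cO)=0$. Therefore \emph{a first order Poisson deformation of $U^\reg$ with $\kappa=0$ is trivial.} The following weight argument is standard in this subject.

\begin{lem}\label{weight}
Let $R_\epsilon$ be a flat Poisson deformation of $R$ over $\C[\epsilon]$. Suppose that it is graded compatibly with $R$, with bracket of degree $-d$ and with $\epsilon$ of degree $w\neq d$. Then it is trivial.
\end{lem}

\begin{proof}
Restrict the deformation to $U^\reg$. The form $\omega_\epsilon$ has weight $d$. The connected group $\C^\times$ acts trivially on $H^2(U^\reg,\C)$, so $\epsilon\kappa$ has weight $w$. Hence $\kappa=0$ and the restriction is trivial. Since $U$ is normal we have $H^0(U^\reg,\cO)=R$, and the sequence $0\to R\to R_\epsilon\to R\to0$ shows that $R_\epsilon$ is the algebra of global functions on the restriction.
\end{proof}

\p We can now show that a graded family with fibre $R$ is constant as soon as it is constant to first order. Let $z_1,\dots,z_l$ be a basis of $\fP^*$. For a graded family $\B$ let $\B^{(j)}:=\B\otimes_P\C[\epsilon]$, where $z_j\mapsto\epsilon$ while $\hbar$ and the other $z_i$ map to zero.

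\begin{prop}\label{rigid}
Let $\B$ be a graded family with fibre $R$ such that every $\B^{(j)}$ is a trivial Poisson deformation. Then there is an isomorphism of graded $\hbar$-algebras
$$\B\cong(\B/\fP^*\B)\otimes\C[\fP].$$
In particular $\B_{t,\lambda}\cong\B_{t,0}$ for all $t$ and $\lambda$.
\end{prop}

\begin{proof}
A homogeneous basis containing $1$ identifies $\B$ with $R\otimes P$. Write the product and the bracket as
$$\mu=\sum_v v\,\mu_v,\qquad\beta=\sum_v v\,\beta_v,$$
where $v$ runs over the monomials in $\hbar,z_1,\dots,z_l$, and $\mu_v,\beta_v:R\otimes R\to R$ have degrees $-\deg v$ and $-d-\deg v$. The terms $\mu_1,\beta_1$ are the operations of $R$. Let $\mu',\beta'$ be obtained by discarding all monomials which involve some $z_i$. These are the operations of $(\B/\fP^*\B)\otimes\C[\fP]$. We keep $(\mu',\beta')$ fixed and modify $(\mu,\beta)$ by graded automorphisms of the $P$-module $R\otimes P$.

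Suppose that $(\mu,\beta)\equiv(\mu',\beta')$ modulo $\m^k$, as is the case for $k=1$. For a monomial $v$ of degree $kd$, consider the operations
\begin{equation}\label{difference}
\mu_1+\epsilon(\mu_v-\mu'_v),\qquad\beta_1+\epsilon(\beta_v-\beta'_v)
\end{equation}
on $R\otimes\C[\epsilon]$. Take the coefficient of $v$ in the associative, Leibniz and Jacobi identities for the two structures, and subtract. The terms which involve only proper divisors of $v$ cancel, and what remains says that (\ref{difference}) satisfies the same three identities. Furthermore $\mu_v(a,b)-\mu_v(b,a)$ equals $\beta_{v/\hbar}(a,b)$ if $\hbar$ divides $v$, and is zero otherwise. The same holds for $\mu'$, and $\beta_{v/\hbar}=\beta'_{v/\hbar}$. Hence the product in (\ref{difference}) is commutative. So (\ref{difference}) is a graded Poisson deformation of $R$ in which $\epsilon$ has degree $kd$.

This deformation is trivial. For $k\geq2$ this is Lemma~\ref{weight}. For $v=z_j$ it is the hypothesis on $\B^{(j)}$, and for $v=\hbar$ both differences are zero. Thus there is a linear map $f_v:R\to R$ with
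\begin{align*}
(\mu_v-\mu'_v)(a,b)&=f_v(a)b+af_v(b)-f_v(ab),\\
(\beta_v-\beta'_v)(a,b)&=\{f_v(a),b\}+\{a,f_v(b)\}-f_v(\{a,b\}).
\end{align*}
These equations are homogeneous, so we may replace $f_v$ by its component of degree $-kd$. The first of them gives $f_v(1)=0$. Put
$$\Phi_k:=\mathrm{id}+\sum_{\deg v=kd}v\,f_v.$$
Since $R$ is non-negatively graded, $\Phi_k-\mathrm{id}$ is locally nilpotent and vanishes in degrees less than $kd$. So $\Phi_k$ is a graded automorphism of $R\otimes P$. By the two equations above, it transports $(\mu,\beta)$ to a structure which agrees with $(\mu',\beta')$ modulo $\m^{k+1}$.

In each degree only finitely many of the $\Phi_k$ differ from the identity. Hence the composite $\cdots\Phi_3\Phi_2\Phi_1$ is a well-defined graded automorphism. It transports the original structure to one which agrees with $(\mu',\beta')$ modulo every power of $\m$, and which therefore equals $(\mu',\beta')$.
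\end{proof}

\p We also need to extend the line bundles $L_j$ over the parameter space. The argument is well known (compare \cite[\S 5.1]{BPW16}), and we include it for completeness.

\begin{lem}\label{linebundle}
Every equivariant line bundle $L$ on $X$ is the fibre of a formal family $\cL$ in which $\cL_k$ is a locally free right $\D_k$-module of rank one, compatibly in $k$.
\end{lem}

\begin{proof}
Cover $X^\reg$ by finitely many stable affine open sets on each of which $L$ has a homogeneous generator. The transition functions are homogeneous units. Suppose that they have been lifted to a cocycle of homogeneous units of $\D_k$. The intersections are affine, so these lift further to homogeneous units $g_{ab}$ of $\D_{k+1}$. The elements $g_{ab}g_{bc}g_{ac}^{-1}-1$ form a \v{C}ech $2$-cocycle of degree zero with values in the central, square zero ideal $\cO\otimes\m^k/\m^{k+1}$.

By (\ref{depth}) we have $H^2(X^\reg,\cO)=0$. So this cocycle is the coboundary of a cochain $(h_{ab})$, which we may take to have degree zero. The units $(1-h_{ab})g_{ab}$ then form a cocycle, and they define $\cL_{k+1}$.
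\end{proof}

\section{Proof of the main theorem}\label{proofsec}

\p We begin by deducing part (2) of Theorem~\ref{main} from part (1). Write $H=H_{t,c}$ and $Q=Q(H)$. The matrix description below can also be derived from the double centraliser theorem \cite[Theorem~1.5]{EG02}. We follow the method of \cite[\S 5]{To17}, which keeps track of $\Gamma$. Using the elements of (\ref{gammabasis}), define a homomorphism of left $H$-modules
$$\varphi:H\longrightarrow\bigoplus_{i=1}^D He,\qquad h\longmapsto(hb_1,\dots,hb_D).$$

Shift the filtration on the $i$th summand by the degree of $b_i$, so that $\varphi$ is filtered. After tensoring with $E^\Gamma$ over $(SV)^\Gamma$, the map $\gr\varphi$ becomes the isomorphism $E\#\Gamma\cong\End_{E^\Gamma}(E)\cong E^D$ of Galois theory. So $\gr\varphi$ is injective with torsion cokernel. It follows that $\varphi$ is injective and that $\gr\Coker\varphi=\Coker\gr\varphi$.

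If $I$ is a non-zero left ideal of $H$ then $\gr I$ is a non-zero torsion-free $(SV)^\Gamma$-module. By (\ref{growth}), for every $x\in\Coker\varphi$ the map $I\to\Coker\varphi$ given by $h\mapsto hx$ has non-zero kernel. Thus the annihilator of $x$ is an essential left ideal, and it contains a regular element. We conclude that $\varphi$ induces an isomorphism $Q\cong\bigoplus_{i=1}^DQe$.

By surjectivity there are $a_1,\dots,a_D\in eQ$ with $a_ib_j=\delta_{ij}e$. By injectivity $\sum_ib_ia_i=1$. Hence
\begin{equation}\label{matrix}
Q\longrightarrow\Mat_D(eQe),\qquad q\longmapsto(a_iqb_j)
\end{equation}
is an isomorphism of algebras. By (\ref{gammaaction}) it sends $\gamma\in\Gamma$ to the matrix $(\gamma_{ij})$.

\p Next we check that $eQe=Q(eHe)$. Let $0\neq h\in eHe$. Right multiplication by $h$ is injective on $He$, because $\gr He$ is a domain. It is therefore injective on $Qe$, and so bijective since $Qe$ has finite length. Thus $h$ is a unit of $eQe$.

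Now let $q\in eQe$. The left ideal $I=\{h\in H:hq\in H\}$ is essential, so $I\cap He\neq0$. Since $H$ is prime, $e(I\cap He)\neq0$. Hence $hq\in eHe$ for some non-zero $h\in eHe$, as required.

Granting part (1), the isomorphism (\ref{matrix}) identifies $Q(H_{t,c})$ with $\Mat_D(\sW_t^\Gamma)$, and the image of each $\gamma\in\Gamma$ does not depend on $c$. Comparison with $c=0$ gives part (2).

\p We turn to part (1), keeping the general notation of Sections~\ref{defsec} and~\ref{famsec}. Put $\A=\D[X]$ and $\B=\D[U]$. By Lemma~\ref{globalbasis} these are graded families with fibres $A$ and $R$. Fix $\K$, $t$ and $\lambda$ as in (\ref{reductions}). There are three steps:
\begin{enumerate}
\item[(i)] restriction of sections embeds $\A_{t,\lambda}$ in $\B_{t,\lambda}$;
\item[(ii)] this embedding induces an isomorphism of skew fields of fractions;
\item[(iii)] $\B_{t,\lambda}$ is isomorphic to $\B_{t,0}$.
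\end{enumerate}

\p Restriction $\A\to\B$ is a homomorphism of $\hbar$-algebras which reduces modulo $\m$ to the inclusion $A\subseteq R$. By Lemma~\ref{globalbasis} it carries a global basis of $\A$ to part of a global basis of $\B$. It therefore remains injective after any central reduction. This is step (i).

\p Step (ii) is the following statement.

\begin{prop}\label{samefield}
$Q(\A_{t,\lambda})=Q(\B_{t,\lambda})$.
\end{prop}

\begin{proof}
Fix $j$ and let $\cL$ be a formal family with fibre $L_j$ as in Lemma~\ref{linebundle}. By Lemma~\ref{globalbasis} we may regard $\cL[X]$ as a submodule of $\cL[U]$, and we may lift $s_j$ to an element $\tilde s\in\cL[X]$ of degree zero. Since $H^0(U,L_j)=s_jR$, the map
$$\B\longrightarrow\cL[U],\qquad b\longmapsto\tilde sb$$
carries a global basis to a global basis, and so it is an isomorphism of right $\B$-modules. Let $\cN\subseteq\B$ be the preimage of $\cL[X]$. It is a right $\A$-submodule containing $\A$.

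Choose a homogeneous basis of $A$, extend it to one of $N_j$, and extend that to one of $R$. By Lemma~\ref{globalbasis} these lift to nested $P$-bases of $\A\subseteq\cN\subseteq\B$. We obtain inclusions of filtered spaces
$$\A_{t,\lambda}\subseteq\cN_{t,\lambda}\subseteq\B_{t,\lambda}$$
whose associated graded spaces are $A\otimes\K\subseteq N_j\otimes\K\subseteq R\otimes\K$.

Let $b\in F_m\cN_{t,\lambda}$ and consider the linear maps
$$F_i\A_{t,\lambda}\longrightarrow F_{i+m}\cN_{t,\lambda}/F_{i+m}\A_{t,\lambda},\qquad a\longmapsto ba.$$
The source has dimension $\dim A_{\leq i}$ and the target has dimension $\dim(N_j/A)_{\leq i+m}$. By Lemma~\ref{chartlem}(3) and (\ref{growth}), the kernel is non-zero for large $i$. Thus $ba\in\A_{t,\lambda}$ for some non-zero $a\in\A_{t,\lambda}$, which means that $b\in Q(\A_{t,\lambda})$.

The spaces $N_1,\dots,N_r$ generate $R$. By induction on the filtration degree, the corresponding spaces $\cN_{t,\lambda}$ generate $\B_{t,\lambda}$. Hence $\B_{t,\lambda}\subseteq Q(\A_{t,\lambda})$.
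\end{proof}

\begin{rem}
The equality $Q(A)=Q(R)$ alone would not suffice here. Filter $\C[x,y]$ with $x$ in degree zero and $y$ in degree one. The subalgebra $\C[y,xy+x^2]$ has associated graded algebra $\C[y,xy]$, whose field of fractions is $\C(x,y)$. Yet its own field of fractions has index two in $\C(x,y)$. This is the reason for introducing the modules $\cN$.
\end{rem}

\p For step (iii) we verify the hypothesis of Proposition~\ref{rigid}. The homomorphism $P\to\C[\epsilon]$ which defines $\B^{(j)}$ turns $\D_2$ into a first order Poisson deformation of $X^\reg$. By Lemma~\ref{globalbasis} and its proof, $\B^{(j)}$ is the algebra of sections of this deformation over $U^\reg$. Its class $\kappa$ lies in $\fP$, and so it restricts to zero on $U^\reg$ by Lemma~\ref{chartlem}(4). Hence $\B^{(j)}$ is trivial by (\ref{firstorder}), and Proposition~\ref{rigid} gives $\B_{t,\lambda}\cong\B_{t,0}$.

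\p Combining the three steps, we obtain isomorphisms of $\K$-algebras
\begin{equation}\label{conclusion}
Q(\A_{t,\lambda})=Q(\B_{t,\lambda})\cong Q(\B_{t,0})=Q(\A_{t,0}),
\end{equation}
which preserve Poisson brackets when $t=0$.

Finally take $A=(SV)^\Gamma$ and $\K=\C$. By (\ref{pbw}) and Theorem~\ref{NL}, both $eH_{t,c}e$ and $eH_{t,0}e$ are of the form $\A_{t,\lambda}$. So (\ref{conclusion}) gives
$$Q(eH_{t,c}e)\cong Q(eH_{t,0}e)=\sW_t^\Gamma.$$
This proves part (1), and with it Theorem~\ref{main}. \hfill$\qed$

\section{Weyl fields}\label{weylsec}

\p\label{diffops} In this section we prove Corollary~\ref{weylcor}. Let $F$ be a finitely generated field extension of $\C$. Write $D_1(F)$ for the ring of differential operators on $F$ and $D_0(F)$ for the Poisson algebra of their symbols, and put $\sD_t(F):=Q(D_t(F))$. If $F$ is purely transcendental then $\sD_t(F)$ is a Weyl field.

Suppose that a finite group $G$ acts faithfully on $F$, and choose a transcendence basis of $F^G$. The monomials in the corresponding partial derivatives form a $G$-fixed basis of $D_t(F)$ over $F$. Hence
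\begin{equation}\label{descent}
\sD_t(F)^G=\sD_t(F^G).
\end{equation}
Together with the Chevalley--Shephard--Todd theorem, this gives the known isomorphism $\sW_t^\Gamma\cong\sW_t$ for complex reflection groups \cite{EFOS17,Sc20}.

\p Let $K\subseteq SL_2(\C)$ be finite and let $[K,K]\subseteq K'\subseteq K$. Define
$$G_n(K,K'):=\{(k_1,\dots,k_n)\in K^n:k_1\cdots k_n\in K'\}\rtimes S_n,$$
acting on $(\C^2)^n$. By Cohen's classification \cite{Coh80}, a group which satisfies the hypotheses of Corollary~\ref{weylcor} is one of the following: a complex reflection group acting on $\h\oplus\h^*$; a group $G_n(K,K')$ with $K$ non-cyclic; or one of the seven groups of types $Q,R,S_1,S_2,S_3,T,U$. In view of Theorem~\ref{main} and (\ref{diffops}), the corollary follows from the next result.

\begin{prop}\label{imprimitive}
If $\Gamma=G_n(K,K')$ with $n\geq2$ and $K$ non-cyclic, then $\sW_t^\Gamma\cong\sW_t$.
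\end{prop}

\p We need two equivariant embeddings in rank one. Let $W$ denote the algebra $W_t$ of $\C^2$, with generators $x,y$. We normalise them by $[y,x]=1$ if $t=1$ and by $\{y,x\}=1$ if $t=0$.

\begin{lem}\label{rankone}
\begin{enumerate}
\item For every finite $K\subseteq SL_2(\C)$ there is a $K$-equivariant embedding $W^{\pm1}\to D_t(\C(\PP^1))$ whose image generates $\sD_t(\C(\PP^1))$.
\item Let $K$ be binary dihedral of order $4m$ with $m$ odd, and let $C_m$ be its cyclic subgroup of order $m$. There is an algebra $W'\cong W$ with $W^{C_m}\subseteq W'\subseteq Q(W^{C_m})$, on whose two generators a generator of $K/C_m$ acts by $\operatorname{diag}(\sqrt{-1},-\sqrt{-1})$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) For $t=0$ take the pullback along the resolution $T^*\PP^1\to\C^2/\pm1$. For $t=1$, recall that $W^{\pm1}$ is equivariantly isomorphic to the quotient of $U(\mathfrak{sl}_2)$ in which the Casimir element takes a certain scalar value. For $a\in\C$ and a non-zero rational $1$-form $\eta$ on $\PP^1$, the rule
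$$\xi\longmapsto\xi+a\,\frac{\operatorname{Lie}_\xi\eta}{\eta}$$
on global vector fields defines a homomorphism $U(\mathfrak{sl}_2)\to D_1(\C(z))$. For $\eta=dz$ the image is generated by $\partial$, $z\partial+a$ and $z^2\partial+2az$, and so it generates the skew field. The Casimir element maps to a non-constant polynomial in $a$. Hence for suitable $a$ the map factors through $W^{\pm1}$, and it is injective there because its associated graded map is the one used for $t=0$.

Replacing $dz$ by $g\,dz$ composes the map with the automorphism $\partial\mapsto\partial+ag'/g$. We take $\eta$ to be the differential of a non-constant $K$-invariant function, which makes the map equivariant.

(2) We may assume that $C_m$ is diagonal, and that $K$ is generated by $C_m$ and the element $\theta:(x,y)\mapsto(y,-x)$. The algebra $W^{C_m}$ is generated by $x^m$, $y^m$ and $h:=\frac12(xy+yx)$, and $\theta(h)=-h$. Write $m=2k+1$ and put
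$$f(h):=\prod_{j=0}^{k-1}\bigl(h+t(j+\tfrac12)\bigr),\qquad x':=x^mf(h)^{-1},\qquad y':=y^mf(-h)^{-1}.$$
Then $\theta(x')=y'$ and $\theta(y')=-x'$. We have $hx=x(h+t)$ and $y^mx^m=\prod_{j=0}^{m-1}(h+t(j+\frac12))$. These give the first of the formulas
$$y'x'=(-1)^k\bigl(h+\tfrac{tm}{2}\bigr),\qquad x'y'=(-1)^k\bigl(h-\tfrac{tm}{2}\bigr),$$
and the second follows by applying $\theta$. Thus $[y',x']=(-1)^km$ for $t=1$. For $t=0$ the relation $\{h,x'\}=mx'$ gives $\{y',x'\}=(-1)^km$.

So the algebra $W'$ generated by $x'$ and $y'$ is isomorphic to $W$. It contains $h$, and hence also $x^m$ and $y^m$. It remains only to diagonalise $\theta$ on the span of $x'$ and $y'$.
\end{proof}

\p We can now prove Proposition~\ref{imprimitive}.

\begin{proof}
Suppose first that $-1\notin K'$. Then $K'$ has odd order, since $-1$ is the only involution in $SL_2(\C)$. As $K'$ contains $[K,K]$, this forces $K$ to be as in Lemma~\ref{rankone}(2), with $K'=C_m$. That lemma identifies the $(K')^n$-invariants of $\sW_t$ with $Q((W')^{\otimes n})$. The quotient $\Gamma/(K')^n$ acts on this Weyl field as the complex reflection group $G(4,4,n)$, and the claim follows from (\ref{diffops}).

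Now suppose that $-1\in K'$, and put $F=\C((\PP^1)^n)$. Lemma~\ref{rankone}(1) identifies the $\{\pm1\}^n$-invariants of $\sW_t$ with $\sD_t(F)$, equivariantly for $\Gamma$. The group $\Gamma/\{\pm1\}^n$ acts faithfully on $F$. By (\ref{descent}) it is enough to show that $F^\Gamma$ is purely transcendental.

The abelian group $K/K'$ acts faithfully on the rational curve $C=\PP^1/K'$, so it is cyclic or a Klein four group. If it is cyclic of order $m$ then, in a suitable coordinate on $C$, the group $\Gamma/(K')^n$ acts on $C^n$ as the complex reflection group $G(m,m,n)$. Its field of invariants is purely transcendental.

In the remaining case we may write $\C(C)=\C(\sqrt u,\sqrt{1-u})$, where $\C(u)$ is the field of $K$-invariants. Let $\sigma_1,\dots,\sigma_n$ be the elementary symmetric functions of $u_1,\dots,u_n$. They generate the invariants of $K^n\rtimes S_n$ in $F$. The elements
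$$v:=\prod_i\sqrt{u_i},\qquad w:=\prod_i\sqrt{1-u_i}$$
are semi-invariants of $K^n\rtimes S_n$, and the common kernel of their characters is $\Gamma$. Hence $F^\Gamma=\C(\sigma_1,\dots,\sigma_n,v,w)$. Since
$$v^2=\sigma_n,\qquad w^2=1-\sigma_1+\dots+(-1)^n\sigma_n,$$
this field is generated by the $n$ elements $v,w,\sigma_2,\dots,\sigma_{n-1}$. It has transcendence degree $n$, so it is purely transcendental.
\end{proof}

\section{A generalisation of the main theorem}

\p The derivation of (\ref{conclusion}) used no property of $Y$ beyond those listed in (\ref{conical}). We have therefore proved a statement about all conical symplectic singularities. It also describes the universal family $\A_\fP:=\A/(\hbar-1)\A$, whose central reductions are the filtered quantisations of $A$.

\begin{thm}\label{general}
Let $Y=\Spec A$ be a conical symplectic singularity.
\begin{enumerate}
\item Any two filtered quantisations of $A$ have isomorphic skew fields of fractions.
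\item The field of fractions of any filtered Poisson deformation of $A$ is isomorphic to $\C(Y)$ as a Poisson field.
\item There is an isomorphism $Q(\A_\fP)\cong Q(\A_{1,0}\otimes\C[\fP])$ of $\C(\fP)$-algebras.
\end{enumerate}
\end{thm}

\begin{proof}
Parts (1) and (2) follow from Theorem~\ref{NL} and (\ref{conclusion}) with $\K=\C$, since $\A_{0,0}=A$. For (3), apply (\ref{conclusion}) with $\K=\C(\fP)$ and with $\lambda$ the generic point of $\fP$.
\end{proof}

\p Part (1) applies, for example, to the nilpotent part of any Slodowy slice. It shows that the skew field of a central reduction of a complex finite $W$-algebra does not depend on the central character.

When $Y$ is the nilpotent cone of a semisimple Lie algebra $\g$ with Cartan subalgebra $\h$, we have $\A_\fP=U(\g)\otimes_{Z(\g)}S(\h)$. Parts (1) and (3) then correspond to the theorems of \cite{Con74} and \cite{GK69} recalled at the start of the paper. The same example shows that the base in (3) cannot in general be replaced by its quotient by the Weyl group. The family over that quotient is $U(\g)$ itself, and the resulting statement would contradict \cite{Pr10}.

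\end{document}
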